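\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\lk}{\operatorname{lk}}

\title{Uniqueness of symplectic cobordisms between pseudo-Anosov mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a closed hyperbolic $3$-manifold which fibers over the circle. We prove that a symplectic form on $\R\times Y$ which agrees outside a compact set with the canonical symplectization of the fibration is symplectomorphic to it. This is an analogue of the Gromov--McDuff theorem on $\R^4$ for a manifold with no moving pseudoholomorphic curves of genus zero. The proof uses the intersection theory of infinitely many rigid curves, one over each nonsingular closed orbit of the pseudo-Anosov flow.

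We deduce that $[0,1]\times Y$ has only one symplectic form with symplectic boundary fibers, up to deformation and diffeomorphism. We also prove the conjectured uniqueness of the symplectic structure on $S^1\times Y$ for all forms which are positive on the fibers of one slice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove a uniqueness theorem for symplectic $4$-manifolds whose ends are modeled on a hyperbolic $3$-manifold. The prototype is the theorem of Gromov \cite{Gr85} and McDuff \cite{McD90} that a minimal symplectic $4$-manifold which agrees with $\R^4$ at infinity is $\R^4$. One starts with a family of embedded pseudoholomorphic curves at infinity, and positivity of intersections forces it to extend to a foliation. The intersection theory of punctured curves, developed by Hutchings \cite{Hut} and Siefring \cite{Sie}, makes this method available for manifolds with cylindrical ends. It leads to the classification of fillings of planar contact manifolds by Wendl \cite{We} and its extension in \cite{LVW}. Chen \cite{Ch} used orbifold spheres in a similar way to trivialize symplectic $s$-cobordisms of elliptic $3$-manifolds.

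The leaves in all of these results have genus zero. A leaf of genus $g$ would have Fredholm index $2-2g$, so for $g>0$ the foliation disappears under a generic perturbation. Hofer \cite{Ho} proposed restoring the index by twisting the Cauchy--Riemann equation with a harmonic form; see also \cite{ACH}. That equation uses the $\R$-action of a symplectization, and its solutions can intersect negatively \cite[Appendix B]{Sie}. It has therefore been unclear whether the uniqueness theorems themselves persist in higher genus.

We show that they do for product cobordisms between mapping tori with pseudo-Anosov monodromy, in every genus. This bears on a conjecture stated by Chen and Matveyev \cite{CM}: if $S^1\times Y$ is symplectic, then $Y$ fibers, and the form is standard up to deformation and diffeomorphism. Friedl and Vidussi \cite{FV} proved the first assertion, and \cite{CM} treats forms which come from a Lefschetz fibration. For hyperbolic $Y$ we prove the second assertion whenever the fibers of a single slice $\{pt\}\times Y$ are symplectic. We do not know how to remove this hypothesis.

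Our curves are rigid, and they lie over the closed orbits of the pseudo-Anosov flow. Cylinders over closed orbits have been used to compare the dynamics at the two ends of a cobordism, for instance by Alves \cite{Al} and Zung \cite{Zu}. We use the fact that they are pairwise disjoint to recover the cobordism itself. Several other ideas are borrowed. The use of Seiberg--Witten invariants of finite covers follows \cite{FV}. The uniform estimates are a counterpart of Handel's global shadowing \cite{Ha} and rest on Gromov's bounded primitives \cite{Gr91}. Shrinking stable arcs in the future and unstable arcs in the past is the device of Hopf's proof of ergodicity, and inflation is due to Lalonde and McDuff \cite{LM}.

\section{Background and main results}

\subsection{Fibered Hamiltonian structures}

Let $Y$ be a closed oriented $3$-manifold, and let $t\colon Y\to\R/\Z$ be a fibration with connected fiber $F=t^{-1}(0)$ of genus at least two. We call a closed $2$-form $\Omega$ on $Y$ \emph{fibered} if it is positive on the fibers. The pair $(dt,\Omega)$ is then a stable Hamiltonian structure \cite[Section 2.1]{Sie}. Its Reeb vector field $R$ is defined by $i_R\Omega=0$ and $dt(R)=1$. Its \emph{symplectization} is $\R\times Y$ with the form
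\[
\omega_\Omega=ds\wedge dt+\Omega .
\]
The same formula defines the \emph{standard} forms on $[0,\ell]\times Y$ and $(\R/\ell\Z)\times Y$. By Moser's argument, cohomologous fibered forms have $\R$-equivariantly symplectomorphic symplectizations.

\subsection{Pseudo-Anosov mapping tori}

We assume throughout that the monodromy is represented by a pseudo-Anosov map $\varphi$; see \cite{FLP} for background. By Thurston's theorem \cite{Th}, this is equivalent to $Y$ being hyperbolic. In particular, the image of $\pi_1(T^2)$ under any map $T^2\to Y$ is cyclic, and \emph{every such map is null-homologous}.

Away from finitely many singular points, $F$ has flat coordinates in which $\varphi(x,y)=(\lambda x,\lambda^{-1}y)$ with $\lambda>1$. The stable leaves are $x=\mathrm{const}$ and the unstable leaves are $y=\mathrm{const}$. We write
\[
Y=(\R\times F)/\bigl((t+1,p)\sim(t,\varphi(p))\bigr)
\]
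and denote the flow of $\partial_t$ by $\varphi^r$. A \emph{closed orbit} is a simple closed orbit of this flow. Distinct closed orbits are not freely homotopic. The metric and the form
\[
dt^2+\lambda^{2t}dx^2+\lambda^{-2t}dy^2,\qquad \Omega_\varphi=dx\wedge dy
\]
descend to $Y$.

Near a singular orbit with $k$ prongs, let $(\rho,\vartheta)$, with $\vartheta\in\R/k\pi\Z$, be polar coordinates for $(x',y')=(\lambda^tx,\lambda^{-t}y)$. We take $(t,\rho e^{2i\vartheta/k})$ as smooth coordinates. The metric above is then bi-Lipschitz to a smooth one, and
\[
\Omega_\varphi=dx'\wedge dy'+(\log\lambda)\,d(x'y')\wedge dt .
\]
Here $dx'\wedge dy'$ is smooth and $x'y'$ is $C^{1,1}$. Cutting off $-(\log\lambda)x'y'$ at $\rho=\ep$ gives a function $H_\ep$ of $C^1$-norm $O(\ep)$ for which $\Omega_\ep=\Omega_\varphi+dH_\ep\wedge dt$ is smooth and fibered. The differences $H_\ep-H_{\ep'}$ are smooth, and
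\begin{equation}\label{e:shift}
\omega_{\Omega_\ep}=d(s+H_\ep)\wedge dt+\Omega_\varphi .
\end{equation}
We call a fibered form, and its symplectization, \emph{canonical} if its class is a positive multiple of $[\Omega_\varphi]$. When $b_1(Y)=1$, every fibered form is canonical.

\subsection{Main results}

\begin{theorem}\label{t:main}
Let $\Omega$ be a canonical fibered form on $Y$, and let $\omega$ be a symplectic form on $\R\times Y$ which equals $\omega_\Omega$ outside a compact set. Then $(\R\times Y,\omega)$ is symplectomorphic to $(\R\times Y,\omega_\Omega)$. If $\omega-\omega_\Omega$ has a compactly supported primitive, the symplectomorphism can be chosen with compact support.
\end{theorem}

In the latter case the fibrations of the two ends extend to a fibration of the whole manifold by symplectic surfaces. If deformations are allowed, no cohomological condition is needed.

\begin{theorem}\label{t:cob}
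Let $\omega$ be a symplectic form on $[0,1]\times Y$ which is positive on the fibers of both boundary components. Then $\omega$ can be deformed through such forms to one which is diffeomorphic to a standard form.
\end{theorem}

\begin{theorem}\label{t:closed}
Let $\omega$ be a symplectic form on $S^1\times Y$ which is positive on the fibers of one slice $\{pt\}\times Y$. Then $\omega$ can be deformed to a form which is diffeomorphic to a standard form. If $b_1(Y)=1$, then $\omega$ itself is diffeomorphic to a standard form.
\end{theorem}

\subsection{Overview}

In Section \ref{s:strips} we construct a pseudoholomorphic annulus over each nonsingular closed orbit. Its boundary lies on the stable leaf of the orbit at the top of the cobordism and on the unstable leaf at the bottom. We also prove estimates which are independent of the orbit. In Section \ref{s:int} we show that the annuli are disjoint. It follows that, at almost every point of the orbit space, their lifts depend continuously on the orbit.

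In Section \ref{s:nbhd} we identify $\omega$ with $\omega_\Omega$ near finitely many cylinders and near a small flow box at such a point. The orbits are chosen so that a graph which fills $F$ can be slid along the flow into this region. In Section \ref{s:proofs} we inflate along the cylinders and realize the sliding by a Hamiltonian isotopy. The remaining, unknown part of the manifold then lies in a subcritical Weinstein domain. There the genus zero theory applies, as we recall in Appendix \ref{a:sub}.

\section{Pseudoholomorphic strips}\label{s:strips}

\subsection{The boundary value problem}

Until Section \ref{ss:conclusion} we assume that $\Omega=\Omega_\ep$ for a small $\ep$, and that $\omega=\omega_\Omega+d\eta$ with $\eta$ supported in $\{|s|<a-1\}$. Put $X=[-a,a]\times Y$. The \emph{collars} of $X$ are the sets $a-1<|s|\le a$.

Fix a complex structure $j$ on the fibers of $Y$, independent of $\ep$. Choose an $\omega$-tame $J$ on $X$ which on the collars satisfies $J\partial_s=R$ and equals $j$ on the fibers. On the collars, $s+it$ is then holomorphic and $\Omega$ is nonnegative on complex lines. Let $\beta(s)$ be a cutoff function which is supported in the collars and equals $1$ on $\partial X$. Since $\ep$ is small, the Lipschitz form
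\[
\omega^\flat=\omega-d(\beta H_\ep)\wedge dt
\]
also tames $J$. It restricts to $\Omega_\varphi$ on $\partial X$.

The universal cover of $X$ is $\wt X=[-a,a]\times\R\times\wt F$. We write $d_t$ for the flat distance on $\wt F$ at time $t$. A point $q\in\wt F$ is \emph{regular} if its stable and unstable leaves $\ell^s(q)$ and $\ell^u(q)$ contain no singular point. It is \emph{periodic} if it lifts a nonsingular periodic point of $\varphi$. Periodic points are regular and dense, and no two of them share a leaf. For regular $q$ the planes
\[
L_q^+=\{a\}\times\R\times\ell^s(q),\qquad L_q^-=\{-a\}\times\R\times\ell^u(q)
\]
are smooth and $\omega^\flat$-Lagrangian. A \emph{strip over $q$} is a $J$-holomorphic map
\[
u\colon[0,1]\times\R\to\wt X,\qquad u(\{1\}\times\R)\subset L_q^+,\quad u(\{0\}\times\R)\subset L_q^- .
\]

The function $(s+it)\circ u$ is nowhere locally constant over the collars, since otherwise unique continuation would confine $u$ to one fiber. Hence interior points are mapped to the interior of $\wt X$, and $t\circ u$ has positive derivative along both boundary lines.

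\subsection{Uniform estimates}

\begin{lemma}\label{l:est}
The set of all strips is uniformly equicontinuous. Moreover, there is a constant $D$ such that every strip $u$ over a regular point $q$ satisfies:
\begin{enumerate}
\item $d_t(p,q)\le D$ for every point $(s,t,p)$ of its image;
\item $t(u(1,\tau+1))-t(u(1,\tau))\ge 1/D$ for all $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Y$ is hyperbolic, $\Omega$ has a bounded primitive on $\wt Y$ \cite{Gr91}. Hence $\omega^\flat$ has a bounded primitive on $\wt X$.

The leaf $\ell^s(q)$ is a geodesic in each of the CAT(0) metrics $d_t$. These metrics have the same geodesics and the same horizontal direction, so they define the same nearest point projection to $\ell^s(q)$. We thus have a $1$-Lipschitz retraction of $\wt Y$ onto $\R\times\ell^s(q)$, which collapses $\ell^u(q)$ to $q$. The same holds with the two leaves exchanged.

Consider a disk of radius $r$ in the domain, or a half-disk of radius $r\le 1/2$ centered on its boundary. Let $E(r)$ be the $\omega^\flat$-area of its image, and let $l(r)$ be the length of the image of its circular boundary. For a half-disk, the retraction lets us close up this arc by a path in $L_q^\pm$ of length at most $Cl(r)$. Stokes' theorem, applied to the bounded primitive and to a local primitive, gives $E\le C\min\{l,l^2\}$. The Cauchy--Schwarz inequality gives $l^2\le CrE'$. Therefore
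\[
rE'\ge c\max\{E,E^2\}.
\]
If this holds for $r\le r_0$, integration gives first $E(r_0/2)\le C$ and then $E(r)\le C(r/r_0)^c$ for $r\le r_0/2$. Morrey's lemma now yields a uniform H\"older estimate.

In particular, the \emph{cross-cuts} $u([0,1]\times\{\tau\})$ have bounded diameter. Retracting a cross-cut onto $\R\times\ell^s(q)$ shows that its upper endpoint is at bounded distance from $\R\times\{q\}$. This proves (1).

If (2) fails, we apply deck transformations and pass to a locally uniform limit of strips. The limit is $J$-holomorphic in the interior, and $s+it$ is constant on an interval of its upper boundary. It then lies in a single fiber, although it meets both components of $\partial\wt X$. This is a contradiction.
\end{proof}

We normalize strips by $t(u(1,0))=0$. The lemma shows that they are uniformly proper. If $q_k\to q$ and all these points are regular, then $L_{q_k}^\pm\to L_q^\pm$ smoothly on compact sets. Equicontinuity excludes bubbling, so any sequence of strips over the $q_k$ has a subsequence converging in $C^\infty_{loc}$ to a strip over $q$. All of this is uniform in compact families of the data $(X,\omega,J)$.

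\begin{lemma}\label{l:uc}
The critical points and double points of a strip are isolated in its interior. So are the intersections of two strips with different images.
\end{lemma}

\begin{proof}
We use the local structure theory of \cite{MW}; see also \cite[Appendix E]{MS}. Since strips are proper, the set of interior points near which one strip has image in another is open and closed. This gives the second statement. In the same way, the set of interior points near which the image of a strip is covered more than once is open and closed. It is empty, because the strip is an embedding near its boundary.
\end{proof}

\subsection{Counting tori}

\begin{lemma}\label{l:tori}
Let $\omega'$ be a symplectic form on $Z=S^1\times Y$ which is cohomologous to a standard form and positive on some fiber.
\begin{enumerate}
\item The class $c_1(\omega')$ vanishes on $[S^1]\times H_1(Y)$.
\item Let $\delta$ be a nonsingular closed orbit of period one. For generic tame $J$, the number of $J$-holomorphic tori homotopic to $S^1\times\delta$ is odd.
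\end{enumerate}
\end{lemma}

\begin{proof}
If $b_1(Y)>1$, then $c_1$ is a Seiberg--Witten basic class \cite{Ta}, and (1) is the adjunction inequality \cite{KM} for tori of square zero. If $b_1(Y)=1$, then (1) follows from $c_1^2=0$ and $c_1[F]\neq0$.

Every torus in $Z$ has class $[S^1]\times h$ for some $h\in H_1(Y)$. Its area is proportional to its \emph{degree} $\int_h dt$. There are no holomorphic spheres, so the $J$-holomorphic tori of degree one form a compact set. They are embedded by the adjunction formula, and they are finite in number for generic $J$. The fundamental group of such a torus has image $\Z\times\langle g\rangle$, where $g\in\pi_1(Y)$ has degree one. Let $\mathcal G$ be the finite set of conjugacy classes which arise from these tori or from closed orbits of period one.

The group $\pi_1(Y)$ is conjugacy separable \cite{HWZ}. It therefore has a finite quotient $G_0$ in which $\delta$ is not conjugate to any other member of $\mathcal G$. Map $\pi_1(Y)$ to $G_0\times\Z/|G_0|$, using the degree for the second factor. Let $Y'\to Y$ be the cover defined by the preimage of the cyclic subgroup generated by $\delta$. It has connected fiber $F'$. Among the members of $\mathcal G$, only $\delta$ lifts to a loop in $Y'$. Let $m\ge1$ be the number of its lifts which are loops. The monodromy of $Y'$ has Lefschetz number $\pm m$. The signed count of holomorphic tori of degree one in $Z'=S^1\times Y'$ is $mN$, where $N$ is the signed count of the tori in (2).

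Let $\mathcal S$ be the set of spin$^c$ structures on $Z'$ whose first Chern class vanishes on $[S^1]\times H_1(Y')$ and has value $\chi(F')+2$ on $F'$. By (1), these are the twists of the canonical spin$^c$ structure of $\omega'$ by the classes $[S^1]\times h$ of degree one. Taubes' theorem \cite{Ta}, together with \cite{LL99} when $b^+=1$, identifies their Seiberg--Witten invariants with the Gromov invariants of these classes.

The latter count unions of disjoint embedded curves of index zero. A component of genus $g$ has square $g-1\ge0$, and the total square is zero. So all components are tori, and by area there is just one, with multiplicity one. Thus the sum of the Seiberg--Witten invariants over $\mathcal S$ is $\pm mN$.

Up to sign this sum depends only on the smooth manifold and, if $b^+=1$, on the chamber determined by $[\omega']$. For a standard form it is, up to sign, the Lefschetz number \cite{IP,MT}. Hence $N=\pm1$.
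\end{proof}

\subsection{Existence of annuli}

\begin{proposition}\label{p:exist}
Over every periodic point $q$ there is a strip which is invariant, up to translation of its domain, under the stabilizer of $q$ in $\pi_1(Y)$.
\end{proposition}

\begin{proof}
Let $\delta$ be the corresponding closed orbit. After passing to a cyclic cover we may assume that it has period one. By Lemma \ref{l:est} we may also assume that $J$ is generic on $\{|s|<a-1\}$. Invariant strips are the lifts of annuli, which we count modulo two.

Attach cylindrical ends to $X$. On them use the form \eqref{e:shift}, letting $H_\ep$ change slowly with $s$ until it equals $H_{\ep'}$. Here $\ep'$ is very small and depends on $\delta$. Extend $J$ by the same rule as on the collars. The Reeb flow of $\Omega_{\ep'}$ equals $\varphi^r$ near $\delta$ and tends to it uniformly as $\ep'\to0$. Hence $\delta$ is nondegenerate, and it is the only Reeb orbit in its homotopy class.

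Let $X_b=[-b,b]\times Y$ for $b\ge a$. For large $b$, let $Z_b$ be obtained by gluing its two boundary components. Our annuli have index zero by Lemma \ref{l:tori}(1), and they are somewhere injective. By Lemma \ref{l:est} they form a compact space over any compact family of data. Their number in $X_b$ modulo two is therefore independent of $b$.

Now let $b\to\infty$. Consider either these annuli or the tori in $Z_b$ homotopic to $S^1\times\delta$. Over the necks they have degree one, so they are graphs over the $(s,t)$-cylinder, that is, Floer trajectories. Their $\Omega_{\ep'}$-energy is bounded by Stokes' theorem. The estimate $E\le Cl^2$ then bounds the diameters of the boundary loops, which consequently stay in a compact part of the leaves. By the compactness theorem \cite{BEHWZ}, a limit consists of:
\begin{itemize}
\item one cylinder in the completion of $X$, asymptotic to $\delta$ at both ends;
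\item Floer trajectories from $\delta$ to itself;
\item in the case of annuli, two half-cylinders which are asymptotic to $\delta$ and have boundary on its stable and unstable leaves.
\end{itemize}

A trajectory from $\delta$ to itself sweeps out a torus in $Y$. It thus has zero energy and is trivial. A half-cylinder closes up to a torus when we add an annulus in the leaf. So $\Omega_\varphi$ integrates to zero over it, and its energy is at most $\max|H_{\ep'}|$. For small $\ep'$ this is less than the energy needed to leave a fixed neighborhood of $\delta$. Since $H_{\ep'}$ vanishes there, the energy is zero and the half-cylinder is trivial.

The trivial half-cylinder is regular. Indeed, the linearized energy identity shows that its kernel vanishes for every choice of $j$. To compute the index, take $j$ to be the flat structure near $\delta$. The equation becomes
\[
x'_s=y'_t+(\log\lambda)y',\qquad y'_s=-x'_t+(\log\lambda)x',
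\]
with $x'=0$ or $y'=0$ on the boundary. A Fourier expansion in $t$ shows that this problem is invertible.

The standard gluing theorem for regular curves at a simple nondegenerate orbit (see \cite{Sa}) now applies. For large $b$ it identifies both the annuli in $X_b$ and the tori in $Z_b$ with the cylinders in the completion of $X$. By Lemma \ref{l:tori} their number is odd.
\end{proof}

We choose one such annulus for each nonsingular closed orbit. Their lifts form a $\pi_1(Y)$-equivariant family of strips $A_q$, indexed by the periodic points.

\section{Intersection theory of the strips}\label{s:int}

\subsection{Disjointness and limit strips}\label{ss:ext}

A \emph{limit strip} over a regular point $p$ is a limit of strips $A_{q_k}$ with $q_k\to p$. Every regular point has at least one. Over each collar, the function $s+it$ is a proper holomorphic map of degree one on the annulus covered by $A_q$. So $A_q$ is the graph of a section $g(s,t)$ there. By Hurwitz's theorem the same holds for limit strips.

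We extend each such strip $A$ over $q$ to a surface $\wh A\subset\R\times\wt Y$. In the upper collar, replace $g(s,t)$ by $g(b(s),t)$. Here $b$ is a fixed function with $b(s)=s$ near $a-1$, with $b=a$ near $a$, and with $b'>0$ wherever $b<a$. The graph stays symplectic because $\Omega\ge0$ on it. Then, as $s$ runs through a long interval $[a,a_1]$, move the boundary curve linearly along $\ell^s(q)$ to $\R\times\{q\}$. By \eqref{e:shift} and Lemma \ref{l:est}(1), this part is symplectic for an $a_1$ independent of $A$. Do the same at the bottom along $\ell^u(q)$.

The surface $\wh A$ depends continuously on $A$ and satisfies Lemma \ref{l:est}(1). It equals $\R\times\R\times\{q\}$ for $|s|\ge a_1$.

\begin{lemma}\label{l:disj}
The surfaces $\wh A_q$ are embedded and pairwise disjoint. Limit strips are embedded, and distinct limit strips have disjoint interiors.
\end{lemma}

\begin{proof}
This is the analogue, for our boundary conditions, of \cite[Theorems 2.2 and 2.3]{Sie}. The parts which we added to different $A_q$ lie over different leaves. So all intersections and singularities of the $\wh A_q$ come from the interiors of the strips, and they count positively. Project to $\R\times Y$ and close up the ends. We obtain symplectic tori in the classes $[S^1\times\delta]$. All intersection numbers of these classes vanish, and so does $c_1$ by Lemma \ref{l:tori}. Positivity of intersections and the adjunction formula give the first statement.

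By Lemma \ref{l:uc}, an interior singularity or intersection of limit strips is isolated. It would force a singularity or intersection of the approximating strips \cite{MW}, which is impossible.
\end{proof}

\subsection{Uniqueness of limit strips}

A point may carry several limit strips. We show that this is exceptional.

\begin{proposition}\label{p:unique}
Let $Q\subset\wt F$ be a flat rectangle without singular points. Let $\mu$ be a product of non-atomic probability measures in the coordinates $x$ and $y$. Then the regular points of $Q$ with more than one limit strip lie in a set of $\mu$-measure zero.
\end{proposition}

\begin{proof}
A loop in $\wt X$ which is disjoint from a strip $A$ has a linking number with $A$, namely the intersection number of $A$ with a spanning chain. By uniform properness, this number is locally constant as the loop and the strip vary.

For a regular point $q'\in Q$ and a pair of signs $e=(e_1,e_2)$, let $\Sigma_e(q')\subset\wt F$ be the sector bounded by the unstable half-leaf from $q'$ in direction $e_1$ and the stable half-leaf in direction $e_2$. Given a cross-cut $c$ of a strip over $q'$, we form a loop $\ell_e(c)$ as follows. Continue $c$ from its upper endpoint by a long segment of $L^+_{q'}$, with $t$ constant, in direction $e_2$. Continue it from its lower endpoint by such a segment of $L^-_{q'}$ in direction $e_1$. Join the two ends by a path with $t$ monotone whose projection lies far out in $\Sigma_e(q')$.

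We claim that for distinct periodic points $q,q'\in Q$ and any cross-cut $c$ of $A_{q'}$,
\begin{equation}\label{e:lk}
\lk(\ell_e(c),A_q)\ne0\quad\Longleftrightarrow\quad q\in\Sigma_e(q').
\end{equation}
The loop misses $A_q$ by Lemmas \ref{l:disj} and \ref{l:est}(1), and because $L^\pm_{q'}\cap L^\pm_q=\emptyset$. This remains true as we slide $c$ along $A_{q'}$ and push the joining path further out. So we may assume that $t$ is very large on $c$. Since $q$ and $q'$ have different $x$-coordinates, $d_t(q,q')$ is then much larger than $D$. Contract $A_q$ to $[-a,a]\times\R\times\{q\}$ along geodesics in $\wt F$. This homotopy keeps the boundary in $L^\pm_q$ and misses the loop. Up to sign, the linking number is therefore the winding number about $q$ of the projection of the loop to $\wt F$. This proves \eqref{e:lk}.

Now let $A\neq A'$ be limit strips over the same point $p$. Their interiors are disjoint. By unique continuation, their boundaries do not agree on an interval. So $A'$ has a cross-cut $c$ which misses $A$. Both strips have their boundaries on $L_p^\pm$, as graphs over the $t$-axis. We can therefore choose $e$ so that the two long segments of $\ell_e(c)$ point away from $A$. Then $\ell_e(c)$ misses $A$.

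It follows that the left side of \eqref{e:lk} has the same truth value for all $(q,A_q)$ in a neighborhood $\mathcal U$ of $(p,A)$ and all $(q',A_{q'})$ in a neighborhood $\mathcal U'$ of $(p,A')$. In either case there is an open quadrant of $\R^2$ which contains none of the differences $q-q'$. Let $E\subset Q$ be the set of points which have a limit strip in $\mathcal U$ and also one in $\mathcal U'$. By approximation, the difference of two points of $E$ never lies in that quadrant.

Divide $Q$ into an $n\times n$ grid of boxes of equal measure. On each diagonal parallel to the quadrant, $E$ meets at most one open box. So $E$ has outer measure at most $2/n$, and it is a null set. We may take $\mathcal U$ and $\mathcal U'$ from a countable base, so countably many such sets $E$ cover all the points in question.
\end{proof}

\subsection{Absence of braiding}

\begin{lemma}\label{l:braid}
Let $q_1,\dots,q_k$ be distinct periodic points in a flat round disk $\Delta\subset\wt F$. Let $\Psi\colon\R\times\Delta\to\R\times\wt Y$ be an embedding with $\Psi(s,p)=(s,0,p)$ for large $|s|$. Suppose that each $\Psi^{-1}(\wh A_{q_i})$ is a graph over $\R$. Then the pure braid formed by these graphs is a power of the full twist.
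\end{lemma}

\begin{proof}
Let $E$ be the complement of the $k$ planes $\wh A_{q_i}$ in $\R\times\wt Y\cong\R^4$. By the Thom isomorphism, $H_1(E)$ is freely generated by their meridians and $H_2(E)=0$. Put $P=\wt F\setminus\{q_1,\dots,q_k\}$. Let $i_\pm\colon P\to E$ be the inclusions at $t=0$ and large $\pm s$. Each is an isomorphism on $H_1$ and onto on $H_2$. By Stallings' theorem \cite{St}, each induces isomorphisms on all quotients of $\pi_1$ by the lower central series.

The maps $i_+$ and $i_-$ are homotopic. To see this, first move both to a time $T$ at which the closed $d_T$-balls of radius $D$ about the $q_i$ are disjoint. Then deform $P$ into the complement of these balls. By Lemma \ref{l:est}(1), we may now vary $s$ freely.

On the other hand, $\Psi$ shows that $i_+\simeq i_-\circ f$, where $f$ is the mapping class of the braid. Thus $g$ and $f_*g$ are conjugate in every nilpotent quotient of $\pi_1(P)$, for each $g$. Two elements of a free group with this property are conjugate \cite[Proposition I.4.8]{LS}. So $f$ fixes every simple closed curve up to isotopy, and it commutes with all Dehn twists. It therefore lies in the center of the pure braid group, which is generated by the full twist.
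\end{proof}

\section{A standard neighborhood}\label{s:nbhd}

\subsection{Dynamical preliminaries}\label{ss:dyn}

\begin{lemma}\label{l:cone}
There is a finite union $B_0$ of nonsingular closed orbits such that the Poincar\'e dual of $[\Omega_\varphi]$ lies in the interior of the cone spanned by their classes in $H_1(Y;\R)$.
\end{lemma}

\begin{proof}
Map the transition graph of a Markov partition to $Y$. Its directed cycles represent the closed orbits and their multiples. These span $H_1(Y;\R)$, since the cone which they generate is dual to the fibered cone \cite{Fr}. The areas of the transitions form a strictly positive real $1$-cycle which represents the dual of $[\Omega_\varphi]$. All nearby $1$-cycles are positive, so they are nonnegative combinations of the finitely many simple directed cycles. Finally, any singular orbit can be replaced by a long nonsingular one whose class is nearly proportional to it.
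\end{proof}

Fix distinct nonsingular periodic orbits $\gamma_1$ and $\gamma_2$ of $\varphi$. Choose a compact segment $S$ in a stable leaf of $\gamma_1$ and a compact segment $U$ in an unstable leaf of $\gamma_2$. Both foliations are minimal. If the segments are long enough, it follows that $F\setminus(S\cup U)$ is a union of open disks and that $\varphi(S)$ meets $U$. We take the segments so far out on their leaves that each is disjoint from all its other iterates. Put
\[
V=\{v\in S:\ \varphi^{k}(v)\in U\text{ for some }k\ge0\}.
\]
This set is finite, because $\varphi^k(S)$ approaches $\gamma_1$. The exponent $k=k(v)$ is unique, and the points of $V$ lie on distinct orbits. Shorten $S$ and $U$ to the smallest segments containing the points $v$ and $\varphi^{k(v)}(v)$ respectively. This only removes free ends from the graph $S\cup U$, so its complement is still a union of disks.

By the Birkhoff--Smale construction \cite{KH}, there is a transitive, locally maximal, hyperbolic Cantor set $\Lambda\subset F$ which avoids the singular points and contains $\gamma_1$, $\gamma_2$, $V$ and $B_0\cap F$. The stable and unstable segments of radius $2D$ about its points form a compact nowhere dense set. Choose a heteroclinic point from $\gamma_1$ to $\gamma_2$ outside this set and outside the support of $H_\ep$. Near it, the stable and unstable leaves of $\Lambda$ cut out a small product $\mathcal C$ of two Cantor sets with the following properties:
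\begin{itemize}
\item its points are regular;
\item their orbits approach $\Lambda$ uniformly in both time directions;
\item the heteroclinic points from $\gamma_1$ to $\gamma_2$ are dense in it.
\end{itemize}

We identify a neighborhood of $\mathcal C$ with one of its lifts. By Proposition \ref{p:unique} there is a point $p\in\mathcal C$ which has a \emph{unique} limit strip $A$, and whose leaves contain no periodic point. Let $\Lambda'\subset\wt F$ consist of all lifts of $\Lambda$ and of the orbit of $p$, other than $p$ itself. This is a closed set of regular points. By our choices,
\begin{equation}\label{e:avoid}
\text{no point of $\Lambda'$ lies on $\ell^s(p)$ or $\ell^u(p)$ within distance $2D$ of $p$.}
\end{equation}

\subsection{Straightening the cylinders}

For a small round disk $\Delta\subset F$ about $p$, let $\Delta_\kappa=\bigcup_{|r|\le\kappa}\varphi^r(\Delta)\cong[-\kappa,\kappa]\times\Delta$ be the corresponding flow box.

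\begin{proposition}\label{p:nbhd}
There are a finite union $B\supset B_0$ of nonsingular closed orbits, a flow box $\Delta_\kappa$, and a symplectic embedding $\Psi$ from a neighborhood of
\[
\{|s|\ge a_2\}\cup\bigl(\R\times(B\cup\Delta_\kappa)\bigr)\subset(\R\times Y,\omega_\Omega)
\]
into $(\R\times Y,\omega)$ which is the identity on $\{|s|\ge a_2\}$, for some $a_2$. In addition, there are polygonal arcs $S',U'\subset F$ and positive integers $T_1,T_2$ such that:
\begin{enumerate}
\item the complement of $G=S'\cup U'$ in $F$ is a union of open disks, and some segment of $B$ of duration one begins and ends on $G$;
\item $\varphi^{T_1}(S')$ and $\varphi^{-T_2}(U')$ lie in $\Delta$;
\item $\varphi^k(S')\cap U'\subset B$ for $0\le k<T_1+T_2$;
\item the union of the arcs $\varphi^i(S')$, $0\le i<T_1$, and $\varphi^{-i}(U')$, $0\le i<T_2$, misses the singular points and misses some point of $\delta\cap F$ for each component $\delta$ of $B$.
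\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the box.} Choose an embedded line $c\subset\wh A$ running from $s=-\infty$ to $s=+\infty$, with $t=0$ over the collars and the ends. If $A'$ is a limit strip over a point of $\Lambda'$, then $\wh{A'}$ misses $c$. This follows from Lemma \ref{l:disj} in the interior, and from \eqref{e:avoid} on the parts which lie over leaves. In particular, $c$ misses its own deck translates. By compactness of strips, there are a number $r_0>0$ and a neighborhood of $c$, cylindrical at infinity, which misses $\wh A_q$ whenever $q$ is within $r_0$ of $\Lambda'$.

By the symplectic neighborhood theorem, for small $\kappa$ and $\Delta$ there is a symplectic embedding $\Psi$ of
\[
\bigl(\R\times\Delta_{6\kappa},\ ds\wedge dt+dx\wedge dy\bigr)
\]
into this neighborhood. We take it to be the identity for large $|s|$, with $\Psi^{-1}(\wh A)=\R\times[-6\kappa,6\kappa]\times\{p\}$. It descends to an embedding into $\R\times Y$.

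The limit strip over $p$ is unique, so $\wh A_q\to\wh A$ as $q\to p$. For periodic $q$ close to $p$, the set $\Psi^{-1}(\wh A_q)$ is therefore the graph of a map $b_q(s,t)\in\Delta$. With $p$ as origin, $b_q\to0$ in $C^1$.

\emph{Step 2: the orbits.} Choose a heteroclinic point $h\in\mathcal C$ from $\gamma_1$ to $\gamma_2$ very close to $p$. All lifts of its orbit, other than $h$ itself, then lie within $r_0/2$ of $\Lambda'$. Choose large integers $M_i$ and $N_i$ such that $\varphi^{N_1}(S)$ and $\varphi^{-M_1}(h)$ are near the same point of $\gamma_1$, and $\varphi^{M_2}(h)$ and $\varphi^{-N_2}(U)$ are near the same point of $\gamma_2$. Put $T_i=M_i+N_i$. For $v\in V$, the sequence
\[
h,\dots,\varphi^{M_2-1}(h),\quad \varphi^{k(v)-N_2}(v),\dots,\varphi^{N_1-1}(v),\quad \varphi^{-M_1}(h),\dots,\varphi^{-1}(h)
\]
is a periodic pseudo-orbit. It is shadowed by a closed orbit $\delta_v$, with an error which tends to zero as the integers grow. Let $q_v$ be the point which shadows $v$. The orbits $\delta_v$ are distinct. Each meets $\Delta$ exactly once, at the point
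\[
\varphi^{T_1}(q_v)=\varphi^{k(v)-T_2}(q_v),
\]
which is close to $h$. Let $B$ be the union of $B_0$ and the $\delta_v$. Let $S'$ be the polygon through the points $q_v$, and let $U'$ be the polygon through the points $\varphi^{k(v)}(q_v)$, in the orders given by $S$ and $U$.

For any fixed $i$, the arc $\varphi^i(S')$ approaches $\varphi^i(S)$, in position and in direction, as the integers grow. The same holds for $U'$. Fix a large $i_0$. For $i_0\le i\le T_1$, all vertices of $\varphi^i(S')$ are close together and away from the singular points. By induction on $i$, its edges are the short segments between them. So this arc is small, and it is close to the set
\[
\gamma_1\cup\{\varphi^n(h):n\le0\}.
\]
It is close to $h$ only when $i=T_1$. Similarly, $\varphi^{-T_2}(U')$ is close to $h$, and for $i_0\le i<T_2$ the arc $\varphi^{-i}(U')$ is close to
\[
\gamma_2\cup\{\varphi^n(h):n\ge1\}.
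\]
This proves (2). It also proves (4), since no iterate of $S$ or $U$ contains $h$ or a periodic point.

The two displayed sets are compact and disjoint. Hence $\varphi^k(S')\cap U'=\emptyset$ for $2i_0\le k<T_1+T_2$. For $0\le k<2i_0$, the arcs $\varphi^k(S')$ and $U'$ can meet only near the points $\varphi^k(v)$ with $k(v)=k$. They meet at most once near each such point, because one arc is almost vertical and the other is almost horizontal. That intersection is the common vertex $\varphi^k(q_v)$. This proves (3), and it shows that $G$ is isotopic to $S\cup U$. Since $k(v)=1$ for some $v$, we also obtain (1).

\emph{Step 3: the cylinders inside the box.} The surfaces $\wh A_q$ project to disjoint symplectic cylinders $C_\delta\subset\R\times Y$, one for each component $\delta$ of $B$. By Step 1, the cylinders over $B_0$ miss the image of $\Psi$. Each of the others meets it in a single $C^1$-small graph. Let $b(s,t)$ be the resulting configuration of points in $\Delta$.

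By Lemma \ref{l:braid}, the braid $s\mapsto b(s,0)$ is a power of the full twist. We make it trivial by composing $\Psi$ with a slow Hamiltonian rotation of $\Delta$ over a long $s$-interval, shrinking the box slightly. Choose $s_0$ so that $b$ equals the constant configuration $B\cap\Delta$ for $|s|\ge s_0$. There is then a smooth family of configurations $b'(s,t)$ which equals $b$ for $|t|\ge4\kappa$, and which equals $B\cap\Delta$ when $|t|\le2\kappa$ or $|s|\ge s_0$.

Multiply $b'$ by a function $m(s,t)\in(0,1]$ with the following properties:
\begin{itemize}
\item $m$ is a small constant on $\{|s|\le s_0,\ 2\kappa\le|t|\le4\kappa\}$;
\item $m=1$ outside a compact subset of $\{\kappa<|t|<5\kappa\}$;
\item $|dm|\le C/\kappa$, with $C$ independent of the small constant.
\end{itemize}
The graphs of $mb'$ are disjoint. They are also $C^1$-small: on the first region because $m$ is small, and elsewhere because $b$ is. Hence they are symplectic. After this modification, $\Psi$ carries $\R\times(\delta\cap\Delta_\kappa)$ into $C_\delta$.

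\emph{Step 4: the cylinders outside the box.} The cylinders $C_\delta$ and $\R\times\delta$ agree at infinity. Their difference is a torus, which is null-homologous. Since $\eta$ has compact support, their truncations have equal areas for $\omega$ and $\omega_\Omega$ respectively. Closing up either cylinder gives a torus of self-intersection zero.

For $\delta=\delta_v$, the complement of the ends and the box in $\R\times\delta$ is a single rectangle. By equality of areas, $\Psi$ extends over it to an area-preserving diffeomorphism onto $C_\delta$. By equality of self-intersections, the identification of normal bundles extends too. The same conclusions hold for the components of $B_0$, where there is no box. The symplectic neighborhood theorem gives the required extension of $\Psi$.
\end{proof}

\section{Uniqueness of symplectic cobordisms}\label{s:proofs}

\subsection{Inflation and sliding}

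This subsection and the next concern only standard forms. We keep the notation of Proposition \ref{p:nbhd}.

\begin{lemma}\label{l:slide}
Let $K\subset\R\times Y$ be compact and disjoint from $\R\times(B\cup\Delta_\kappa)$. Then there is a closed $2$-form $\Theta$ on $Y$ with the following properties.
\begin{enumerate}
\item It is a positive combination of Thom forms of the components of $B$. It is nonnegative on the fibers and cohomologous to $\Omega$, and its pullback vanishes near $K$.
\item For large $c$, a Hamiltonian diffeomorphism of $(\R\times Y,\omega_{\Omega+c\Theta})$ moves $K$ off $\R\times(G\cup B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\in[0,1]$ put
\[
S_r=\varphi^{(1-r)(T_1-\kappa)}(S'),\qquad U_r=\varphi^{-(1-r)(T_2-\kappa)}(U').
\]
Then $S_0\cup U_0\subset\Delta_\kappa$ and $S_1\cup U_1=G$. By Proposition \ref{p:nbhd}(3), $S_r\cap U_r\subset B$ for every $r$. Let $P$ be the union of all these arcs. By Proposition \ref{p:nbhd}(4), it misses the singular orbits and a point of each component of $B$.

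By \eqref{e:shift}, we can decrease $\ep$ by adding a smooth function on $Y$ to the coordinate $s$. This does not affect the statement. We may therefore assume that $\Omega=\Omega_\varphi$ near $P\cup B$.

For each component $\delta$ of $B$, choose a thin tubular neighborhood $N_\delta$ which misses the projection of $K$. Choose a map $\pi_\delta$ from $N_\delta$ to the unit disk which is an orientation-preserving diffeomorphism on each disk $t=\mathrm{const}$. We can take it to be constant along the flow, except near one point of $\delta\setminus P$. Let $\sigma$ be a nonnegative, compactly supported $2$-form of integral one on the open unit disk, positive on the disk of radius $2/3$. By Lemma \ref{l:cone}, there are weights $w_\delta>0$ for which
\[
\Theta=\sum_\delta w_\delta\,\pi_\delta^*\sigma
\]
is cohomologous to $\Omega$. This gives (1).

The Reeb field $R_c$ of $\Omega+c\Theta$ is pointwise a convex combination of $R$ and the field $R_\infty$ defined by $d\pi_\delta(R_\infty)=0$ and $dt(R_\infty)=1$. It is therefore bounded uniformly in $c$, and it equals $\partial_t$ near $P$.

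Let $N'$ be the union of the tubes $|\pi_\delta|<1/3$. Choose a smooth family of functions $\chi_r$ on $Y$ which equal $-(T_1-\kappa)$ near $S_r\setminus N'$ and $T_2-\kappa$ near $U_r\setminus N'$. The Hamiltonian vector field of $s\chi_r$ is
\[
\chi_rR_c+s\,\xi_{r,c}-s\,d\chi_r(R_c)\,\partial_s,
\]
where $\xi_{r,c}$ is the Hamiltonian vector field of $\chi_r$ on the fibers with respect to $\Omega+c\Theta$. The flow is complete. Along trajectories which start in $K$, the coordinate $s$ is bounded uniformly in $c$.

On the shells $1/3\le|\pi_\delta|\le2/3$, both $\xi_{r,c}$ and $R_c-R_\infty$ are $O(1/c)$. For large $c$, these trajectories therefore cannot cross a shell, and they never reach $\R\times N'$. Outside $\R\times N'$, the vector field is the velocity of the moving sets $\R\times S_r$ and $\R\times U_r$ in a neighborhood of them. A trajectory from $K$ which ended on $\R\times G$ would thus have started on $\R\times(S_0\cup U_0)$. That set misses $K$, which proves (2).
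\end{proof}

\subsection{A subcritical domain}

A \emph{subcritical domain} in a symplectic $4$-manifold is a compact connected submanifold of codimension zero with a Weinstein structure whose critical points have index at most one.

\begin{lemma}\label{l:engulf}
Let $\Omega'$ be a fibered form, and let $G\subset F$ be a graph whose complement is a union of open disks. Let $I$ be a Reeb trajectory of duration one which begins and ends on $G$. Then every compact set $K$ disjoint from $\R\times(G\cup I)$ lies in the interior of a subcritical domain of $(\R\times Y,\omega_{\Omega'})$.
\end{lemma}

\begin{proof}
Use the Reeb flow to identify $Y$, cut along $F$, with $[0,1]\times F$. Then $\Omega'$ is pulled back from $F$, and $I=[0,1]\times\{o\}$ for some point $o$. Let $f$ be the return map, so that $o$ and $f(o)$ lie on $G$. Choose a large closed disk $D_i$ in each component of $F\setminus G$ and a small $\epsilon>0$. Let $F_0$ be the complement of a small open disk about $o$, and let $C$ be large. Making these choices in this order, we can arrange that the disks $D_i$ and $f^{-1}(D_i)$ lie in the interior of $F_0$, and that $K$ lies in the interior of
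\[
W=[-C,C]\times\Bigl(\bigl([\epsilon,1-\epsilon]\times F_0\bigr)\cup\bigcup_i\bigl([-\epsilon,\epsilon]\times D_i\bigr)\Bigr).
\]

Choose Weinstein primitives $\alpha_0$ of $\Omega'$ on $F_0$ and $\alpha_i$ on $D_i$, the latter with a single critical point. Two primitives on a disk differ by an exact form. So there is a function $h$ on $[\epsilon,1-\epsilon]\times F_0$, vanishing near $t=1/2$ and near $\partial F_0$, for which $\alpha_0+dh$ and the $\alpha_i$ fit together to a smooth primitive $\alpha$ of $\Omega'$. Put $k(t)=\sin(2\pi t)/4\pi$. The primitive $\alpha+s\,dt+d(sk)$ of $\omega_{\Omega'}$ has Liouville vector field
\[
Z_t+\bigl((1+k')s+\partial_th\bigr)\partial_s-k\,\partial_t .
\]
Here $Z_t$ is the Liouville field of $\alpha$ on the fibers, and $\partial_th$ is read as zero for $|t|\le\epsilon$. For large $C$ this field points out of every face of $W$. We may therefore round the corners.

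Let $g$ be a function of the $Y$-variable which agrees with Lyapunov functions of the $\alpha_i$ near $t=0$ and with one of $\alpha_0$ near $t=1/2$. For large $M$, the function $s^2+g+M\cos(2\pi t)$ is a Lyapunov function on $W$. Its critical points over $t=0$ have index one, and those over $t=1/2$ have index at most one. We can adjust it in a collar so that it is constant on $\partial W$. Thus $W$ is a subcritical domain.
\end{proof}

\subsection{Proofs of the main results}\label{ss:conclusion}

We begin with the compactly supported case of Theorem \ref{t:main}.

\begin{theorem}\label{t:cpt}
Let $\Omega$ be a canonical fibered form, and let $\omega=\omega_\Omega+d\eta$ be symplectic, with $\eta$ compactly supported. Then a compactly supported diffeomorphism of $\R\times Y$ pulls $\omega$ back to $\omega_\Omega$.
\end{theorem}

\begin{proof}
After rescaling the flat coordinates and conjugating by an $\R$-equivariant symplectomorphism, we may assume that $\Omega=\Omega_\ep$. Let $\Psi$ be given by Proposition \ref{p:nbhd}. Choose a compact smooth domain $K$, disjoint from $\R\times(B\cup\Delta_\kappa)$, such that $\Psi$ is defined outside the interior of $K$. Let $\Theta$ be given by Lemma \ref{l:slide}, and extend $\Theta'=\Psi_*\Theta$ by zero. For every $c\ge0$, the forms
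\[
\omega_\Omega^c=\omega_\Omega+c\Theta,\qquad \omega^c=\omega+c\Theta'
\]
are symplectic, and $\Psi^*\omega^c=\omega_\Omega^c$.

Fix a large $c_0$. The components of $B$ are Reeb orbits of $\Omega+c_0\Theta$. By Lemmas \ref{l:slide} and \ref{l:engulf} and Proposition \ref{p:nbhd}(1), $K$ lies in the interior of a subcritical domain $W$ for $\omega_\Omega^{c_0}$. The hypersurface $\Psi(\partial W)$ bounds a compact connected domain $W'\subset\R\times Y$. Its intersection form vanishes, since that of $\R\times Y$ does. Lemma \ref{l:sub} extends $\Psi$, from the exterior of $W$, to a compactly supported diffeomorphism $\Phi$ with $\Phi^*\omega^{c_0}=\omega_\Omega^{c_0}$.

It remains to undo the inflation. Write $\Theta=\Omega+d\zeta$ on $Y$. The compactly supported class of $\Theta'-\Theta$ is dual to a combination of the null-homologous tori $C_\delta-\R\times\delta$. So $\Theta'=\Theta+d\eta'$ with $\eta'$ compactly supported. We then have
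\[
\frac{d}{dc}\frac{\omega_\Omega^c}{1+c}=\frac{d(\zeta-s\,dt)}{(1+c)^2},\qquad
\frac{d}{dc}\frac{\omega^c}{1+c}=\frac{d(\zeta-s\,dt+\eta'-\eta)}{(1+c)^2}.
\]
The two Moser vector fields agree outside a compact set. They grow at most linearly in $s$, so they are complete. Their flows give diffeomorphisms $\psi$ and $\psi'$, equal outside a compact set, with
\[
\psi^*\omega^{c_0}_\Omega=(1+c_0)\omega_\Omega,\qquad \psi'^*\omega^{c_0}=(1+c_0)\omega .
\]
The required diffeomorphism is $\psi'^{-1}\circ\Phi\circ\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\nu$ be a closed $1$-form on $Y$. Its $\omega_\Omega$-dual vector field is $\R$-invariant. Multiply this field by a function $\rho(s)$ which equals $0$ near $-\infty$ and $1$ near $+\infty$, and let $\psi$ be the time-one flow. Then $\psi^*\omega$ still equals $\omega_\Omega$ outside a compact set. Cartan's formula shows that $\psi^*\omega-\omega$ represents the class of $d\rho\wedge\nu$ in $H^2_c(\R\times Y)\cong H^1(Y)$. We can thus choose $\nu$ so that $\psi^*\omega-\omega_\Omega$ has a compactly supported primitive. Now apply Theorem \ref{t:cpt}.
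\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closed}]
Let $\Omega$ be the restriction of $\omega$ to the slice. After an isotopy, and after reversing $s$ if necessary, $\omega=\omega_\Omega$ near the slice. Inserting a long standard neck is a deformation of $\omega$. In the neck we add a small term $d\rho\wedge\nu$, chosen so that $\omega$ becomes cohomologous to a standard form.

Next we make the form on the slice canonical. By Lemma \ref{l:cone}, for large $c$ the class $c[\Omega_\varphi]-[\Omega]$ is dual to a nonnegative combination of the components $\delta$ of $B_0$. We add these classes one at a time.

Choose a tame $J$ for which $s+it$ is holomorphic on the neck. Lemma \ref{l:tori}, applied in a cyclic cover, and compactness give a $J$-holomorphic torus homotopic to $S^1\times\delta$. The torus is simple, because $\Z\times\langle\delta\rangle$ is a maximal abelian subgroup. By the adjunction formula it is embedded, with trivial normal bundle. It is positively transverse to the fibers of a generic slice in the neck.

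Pull back a nonnegative bump form by the projection of a thin tubular neighborhood of the torus to a disk. The level sets of this projection are symplectic. So adding any positive multiple of the pullback keeps $\omega$ symplectic. It also keeps $\omega$ positive on the fibers of that slice and cohomologous to a standard form. After finitely many such steps, the form on the slice is canonical.

Cut along the slice and attach cylindrical ends. The result satisfies the hypothesis of Theorem \ref{t:cpt}. If we close up again with a long enough neck, the compactly supported diffeomorphism descends. This proves the first statement.

If $b_1(Y)=1$, then $b^+=1$, and the original form is cohomologous to a standard one. A deformation between cohomologous forms can then be replaced by an isotopy \cite{McD98,LL01}. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cob}]
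The restrictions $\Omega_0$ and $\Omega_1$ of $\omega$ to the boundary components are cohomologous, say $\Omega_0=\Omega_1+d\zeta$. After reversing $s$ if necessary, attach a long collar to the upper boundary with the form $\omega_{\Omega_1}+d(\rho\zeta)$, where $\rho(s)$ increases slowly from $0$ to $1$. This is a deformation of the allowed kind. Now glue the two boundary components. The deformation in the preceding proof keeps the fibers of a slice symplectic, and the final diffeomorphism is the identity near that slice. Cutting along the slice gives the result.
\end{proof}

\appendix

\section{Subcritical domains}\label{a:sub}

The following lemma is a version of the uniqueness of subcritical fillings \cite{Gr85,McD90,We}. We include a proof because we need the symplectomorphism to be prescribed near the boundary. We use the Gromov--McDuff theorem in the form \cite[Theorem 9.4.2]{MS}: a connected minimal symplectic $4$-manifold which is identified with $\C^2$ outside a compact set is symplectomorphic to $\C^2$, by a map which agrees with that identification near infinity.

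\begin{lemma}\label{l:sub}
Let $W$ be a subcritical domain. Let $W'$ be a compact connected symplectic $4$-manifold with zero intersection form. Then any germ of a symplectomorphism between neighborhoods of $\partial W$ and $\partial W'$ extends to a symplectomorphism $W\to W'$.
\end{lemma}

\begin{proof}
Attach the same cylindrical end to both manifolds, obtaining $\wh W$ and $\wh W'$. We first construct a symplectomorphism $\Phi\colon\wh W'\to\wh W$ which is the identity near infinity.

The domain $W$ is built from $0$-handles and $1$-handles. Hence $\wh W$ is symplectomorphic to $\wh P\times\C$, where $\wh P$ is the completion of a disk with holes $P$ \cite{CE}. Enlarge $P$ so that $W\subset\operatorname{int}(P)\times\C$. Embed $P$ in $\C$ preserving area, and pick a point $z_i$ in each hole. Replacing $W$ by $W'$ in $\C^2$ gives a manifold $M$.

We claim that $M$ is minimal. Compactify a large bidisk to $S^2\times S^2$, and compactify the corresponding part of $M$ in the same way. Take an almost complex structure which is generic on $W'$ and standard elsewhere. By \cite{McD90}, the spheres $\{z\}\times S^2$ with $z\notin P$ are fibers of a ruling whose singular fibers are pairs of exceptional spheres. One sphere in such a pair would miss the section at infinity. It would then lie in $\wh W'$, whose intersection form vanishes. So there are no singular fibers, and the claim follows.

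The Gromov--McDuff theorem now gives a symplectomorphism $\Phi\colon M\to\C^2$ which is the identity near infinity. Compactify again, using a larger bidisk with factors of equal area. The planes $\Phi(\{z_i\}\times\C)$ close up to holomorphic spheres for a tame almost complex structure which is standard near infinity. Join it to the standard structure through such structures. By \cite{Gr85}, the spheres in the class of the second factor through the points $(z_i,\infty)$ move by an isotopy, and they remain disjoint. Near these points they are graphs over the second factor, and we flatten them there.

We thus obtain a compactly supported isotopy of disjoint symplectic planes, ending at the planes $\{z_i\}\times\C$. It extends to a compactly supported Hamiltonian isotopy. So we may assume that $\Phi$ preserves these planes. The group of compactly supported symplectomorphisms of $\R^2$ is connected, and $\pi_2(\mathrm{Sp}(2))=0$. By the symplectic neighborhood theorem, we may therefore assume that $\Phi$ is the identity near the planes. The inclusion of $P$ in $\wh P$ extends to an area-preserving embedding of $\C\setminus\{z_i\}$. Hence $\Phi$ induces a symplectomorphism $\wh W'\to\wh W$ which is the identity near infinity.

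Finally we move the support of $\Phi$ into $W'$. Let $\alpha$ be the Liouville form of $\wh W$. On the end, including a thin collar of $\partial W'$, the form $\Phi^*\alpha-\alpha$ is closed and vanishes near infinity. It is therefore exact there. So $\wh W'$ has a Liouville form which equals $\alpha$ on the end and on that collar. Let $\phi_r$ and $\phi'_r$ be the two Liouville flows. For large $r$, the symplectomorphism $\phi_{-r}\circ\Phi\circ\phi'_r$ is the identity on the end and near $\partial W'$. Its inverse restricts to the required map.
\end{proof}

\end{document}
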